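\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cU}{{\cal U}}
\newcommand{\cV}{{\cal V}}
\newcommand{\cX}{{\cal X}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cI}{{\cal I}}
\begin{document}

\begin{flushright}
Claude. Autonomous unpublished manuscript
\end{flushright}
\begin{center}
\large{\bf Exact separation of the regular eigenstates\\
on KAM sets of the Robnik billiard}
\end{center}

{\bf Abstract.}
Li and Robnik observed numerically that the fraction of regular eigenstates of the Robnik billiard is close to the classical measure of the regular component. We prove an exact equality of this kind for the Dirichlet eigenfunctions, for all shape parameters $\lambda$ outside a set of Hausdorff dimension zero, in two situations. For $0<\lambda<(\sqrt2-1)/2$ it holds in the core of the main island. There the states that concentrate entirely on single invariant tori have natural density equal to the Liouville measure of those tori. For small $\lambda$ it holds on a union of tori whose measure tends to one as $\lambda\to0$. The proof shows that the parts of an eigenstate on the two sides of a torus must have the same level velocity, and then compares the classical velocities.

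\section*{Explanation of the results}

We consider the billiard of Robnik (1983),
\begin{equation}
\cB_\lambda=\{w=z+\lambda z^2:\ |z|\le1\},\qquad 0<\lambda<1/4,
\end{equation}
whose boundary is analytic with positive curvature. Li and Robnik (1994) classified 192 consecutive eigenstates at $\lambda=0.15$ by inspection. They found the regular fraction $0.365$, against the classical value $0.360$. The conjecture of Percival (1973) predicts equality in the high energy limit.

Let $\Psi_j$ be any orthonormal basis of solutions of
\begin{equation}
\Delta\Psi_j+E_j\Psi_j=0,\qquad \Psi_j|_{\partial\cB_\lambda}=0,\qquad E_1\le E_2\le\dots,
\end{equation}
and put $h=E_j^{-1/2}$. The classical phase space $\cX$ consists of positions ${\bf r}=(x,y)$, where $w=x+iy$, and unit momenta ${\bf p}$. It includes the two orbits that glide along the boundary. Its normalized Liouville measure is $\mu_L$. Let $\mu_j$ be the Husimi measure of $\Psi_j$, that is, its Gaussian-smoothed Wigner function with momenta scaled by $h$. A {\em quantum limit} is a weak limit of a subsequence of the $\mu_j$. It is an invariant probability measure on $\cX$, and the local Weyl law states that
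\begin{equation}
\frac1N\sum_{j\le N}\mu_j\to\mu_L \label{weyl}
\end{equation}
(G\'erard and Leichtnam 1993).

We say that a compact invariant set $\cK$ {\em separates the spectrum} if there is a set $\cR$ of indices such that every quantum limit along $\cR$ is carried by $\cK$, and
\begin{equation}
\frac{\#\{j\in\cR:j\le N\}}{N}\to\mu_L(\cK),\qquad
\frac1N\sum_{j\le N,\ j\notin\cR}\mu_j\to\mu_L|_{\cX\setminus\cK}. \label{sep}
\end{equation}
For a union of tori this is Percival's division into regular states and the rest. By (\ref{weyl}), no set of indices of larger upper density can concentrate on $\cK$.

Quasimodes on KAM tori have long been known (Colin de Verdi\`ere 1977, Lazutkin 1993, Popov 2000), but they need not be close to eigenfunctions (Arnold 1972). Gomes (2018) proved Percival's conjecture for almost all mushroom billiards, whose phase space is sharply divided. For one-parameter KAM families on closed manifolds, Gomes (2023) disproved quantum ergodicity. On surfaces, Gomes and Hassell (2022) obtained quantum limits with some positive mass on a torus. Asch and Knauf (1999) showed that most high energy Bloch functions of a periodic potential concentrate near KAM tori. Li and Zworski (2026) found a sequence of bouncing ball eigenfunctions in almost every stretched stadium. Here we obtain full mass and the exact density in a KAM billiard, using only the single parameter $\lambda$.

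Both theorems refer to one set $\cN$ of Hausdorff dimension zero, constructed below. Let $O$ be the period two orbit along the symmetry axis.

{\bf Theorem 1.} {\em Let $0<\lambda<(\sqrt2-1)/2$, $\lambda\notin\cN$, and $n\ge2$. There is a compact set $\cK$, consisting of $O$ and nested invariant tori that shrink to $O$, with the following properties. Write $\cU$ for the open tube bounded by the outermost torus, and call the regions between consecutive tori gaps.

(a) Every tube $\cU'$ bounded by a torus of $\cK$ has $\mu_L(\cU'\setminus\cK)\le C\mu_L(\cU')^n$. In particular $\mu_L(\cK)>0$.

(b) Every quantum limit with $\mu(\cU)>0$ is the invariant probability measure of $O$ or of one torus of $\cK$, or else is carried by the closure of one gap.

(c) $\cK$ separates the spectrum, and every quantum limit along $\cR$ is carried by a single torus or by $O$. The measures of $O$ and of almost every torus of $\cK$ are quantum limits.}

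{\bf Theorem 2.} {\em For small $\lambda\notin\cN$ there is a compact union $\cK_\lambda$ of invariant tori, with $\mu_L(\cK_\lambda)\to1$ as $\lambda\to0$, which separates the spectrum. The support of every quantum limit is either contained in $\cK_\lambda$ or disjoint from it.}

The interval in Theorem 1 is the whole range in which $O$ is elliptic. It contains $0.15$, but we cannot decide whether a prescribed number belongs to $\cN$. Our sets need not exhaust the regular component, so we do not derive the number $0.360$. We make no claim about equidistribution of individual irregular states.

\section*{Level velocities}

Define
\begin{equation}
g={\rm Re}\,\frac{2z}{1+2\lambda z},\qquad v(\mu)=\frac1{\mu(\cX)}\int g\,d\mu .
\end{equation}
For a simple level, $\int g|\Psi_j|^2=-\frac12\,d\log E_j/d\lambda$, so we call $v(\mu)$ the {\em velocity} of $\mu$. A {\em quasimode} will mean an $L^2$-bounded sequence $u_j\in H^2\cap H^1_0$, indexed by a subsequence, with $\|(\Delta+E_j)u_j\|=O(h^\infty)$.

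{\bf Lemma 1.} {\em For $\lambda$ outside a set $\cN_0$ of Hausdorff dimension zero, every quasimode satisfies}
\[
\int g|u_j|^2-\|u_j\|^2\int g|\Psi_j|^2\to0 .
\]

{\em Proof.} Give $H^1_0$ of the unit disk the Dirichlet inner product. By conformal invariance, the numbers $1/E_j$ are the eigenvalues of the form
\[
Q_\lambda(\psi)=\int|1+2\lambda z|^2|\psi|^2 ,
\]
which is defined and convex for all real $\lambda$. By the principle of Fan (1949), the sum $\Sigma_m(\lambda)$ of its $m$ largest eigenvalues is the maximum of $\sum_{i\le m}Q_\lambda(\psi_i)$ over orthonormal systems. So $\Sigma_m$ is convex, and $0\le\Sigma_m\le Cm$ on $[-1,1]$. Hence $\sigma=\sum_m m^{-3}\Sigma_m''$ is a finite measure on $[-\frac12,\frac12]$.

Let $\cN_0$ be the set of $\lambda$ at which $\limsup_{t\to0}t^{-s}\sigma([\lambda-t,\lambda+t])=\infty$ for every $s>0$. By the Vitali covering lemma it has zero $s$-dimensional measure for every $s>0$. If $\lambda\notin\cN_0$, there is $s\in(0,1]$ such that, for all $m$ and $|t|\le1/4$,
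\begin{equation}
\Sigma_m(\lambda+t)\le\Sigma_m(\lambda)+t\Sigma_m'(\lambda)+Cm^3|t|^{1+s}. \label{taylor}
\end{equation}

Let $m$ be the first index with $|E_m-E_j|\le\epsilon$, where $\epsilon$ is small. Then $m\le CE_j$. Let $\psi$ be any unit vector in the span of the levels within $\epsilon$ of $E_j$. Use the first $m-1$ eigenvectors $\psi_i$, together with $\psi$, as a trial system. With a dot for $\partial_\lambda$, convexity of $Q_\lambda$ gives
\[
\Sigma_m(\lambda+t)\ge\Sigma_m(\lambda)-C\epsilon+t\Big(\sum_{i<m}\dot Q(\psi_i)+\dot Q(\psi)\Big).
\]
Comparing with (\ref{taylor}) at $t=\pm\sqrt\epsilon$, we see that $\dot Q(\psi)$ lies within $CE_j^3\epsilon^{s/2}$ of a number independent of $\psi$.

If $u$ is the corresponding function on $\cB_\lambda$, then $\dot Q(\psi)=2\int g|u|^2/\|\nabla u\|^2$ and $\|\nabla u\|^2=(E_j+O(\epsilon))\|u\|^2$. Take $\epsilon=E_j^{-10/s}$. Then $\int g|u|^2/\|u\|^2$ varies by only $O(1/E_j)$ over the span. The span contains $\Psi_j$, and it contains $u_j$ up to $O(h^\infty)$. $\Box$

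We next express $v$ on the surface of section. Let $\Gamma$ be the open cylinder of Birkhoff coordinates $(s,\xi)$, where $\xi=\cos\delta$ and $\delta$ is the angle with the tangent. Let $\beta$ be the bounce map. An invariant measure on $\cX$ is the suspension of a $\beta$-invariant measure $\nu$, plus multiples of the gliding orbits. We use the same letter for an invariant subset of $\Gamma$ and for the union of its trajectories.

For a smooth vector field ${\bf U}$, the bounded quantity ${\bf U}\cdot{\bf p}$ has derivative ${\bf p}\cdot(\nabla{\bf U}){\bf p}$ along chords. At a bounce it jumps by $-2\sin\delta\ {\bf U}\cdot{\bf n}$, where ${\bf n}$ is the outer normal. For ${\bf U}={\bf r}$ the derivative is $1$, and ${\bf U}\cdot{\bf n}$ is the support function $P$. For ${\bf U}=z^2-1$, which is $\partial_\lambda w$ up to a translation, the derivative is $g$ and
\begin{equation}
V:={\bf U}\cdot{\bf n}=\frac{4\lambda\sin^2(\arg z)}{|1+2\lambda z|}. \label{V}
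\end{equation}
Taking time averages we obtain, for measures with no gliding part,
\begin{equation}
v=\frac{\int a\,d\nu}{\int b\,d\nu},\qquad a=2V\sin\delta,\quad b=2P\sin\delta. \label{ab}
\end{equation}
Write $a\simeq a'$ if $a-a'=W\circ\beta-W$ with $W$ bounded. Such changes of $a$ and $b$ do not affect time averages or (\ref{ab}). They include translations of the table. The gliding orbits have velocity $v_0=\dot R/R$, where $2\pi R$ is the perimeter.

\section*{Tori as barriers}

We use the following standard facts (G\'erard and Leichtnam 1993, Burq 1997). The limit measures of a quasimode $u$ are invariant. The boundary function $f=h\partial_nu$ is bounded in $L^2$, and Rellich's identity gives
\begin{equation}
2\|u\|^2=\int P|f|^2ds+o(1). \label{rellich}
\end{equation}
The semiclassical measure of $f$ on $\Gamma$ is $4\sin\delta\ \nu$.

A {\em barrier} is a union of disjoint smooth closed curves $T,\beta T,\dots,\beta^{r-1}T$ in $\Gamma$ such that $\beta^r$ acts on $T$ as a Diophantine rotation in some smooth parameter. Its trajectories fill a torus, which carries a unique invariant probability measure. A {\em cell} is an open invariant set with compact closure in $\Gamma$, bounded by finitely many disjoint barriers and lying on one side of each. The complement in $\cX$ of the closure of such a set is also called a cell.

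{\bf Lemma 2.} {\em Suppose $\mu_j\to\mu$ along a subsequence, and let $D$ be a cell. Along a further subsequence there is a quasimode whose limit measure $\mu'$ is carried by $\overline D$ and equals $\mu$ on $D$.}

{\em Proof.} Suppose first that $\overline D$ is compact in $\Gamma$. Let ${\cal S}$ be the boundary operator with kernel $\frac i4H_0^{(1)}(|{\bf r}-{\bf r}'|/h)$. Green's formula gives ${\cal S}f=0$ for $f=h\partial_n\Psi_j$.

By Hassell and Zelditch (2004), ${\cal S}$ is the sum of a pseudodifferential operator, a Fourier integral operator associated with $\beta$, both of size $h$, and an operator microlocalized arbitrarily near $|\xi|=1$. The first has leading symbol $ih/(2\sin\delta)$. The second is elliptic by the large argument expansion of $H_0^{(1)}$. Thus, microlocally on compact subsets of $\Gamma$,
\[
{\cal S}=h\Lambda(1-M),
\]
where $\Lambda$ is elliptic pseudodifferential and $M$ is an elliptic quantization of $\beta$. We cut $M$ off outside a large compact subset of $\Gamma$ and write $M^{-1}$ for its microlocal inverse on that subset.

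{\em Step 1: a cutoff commuting with $M$.} Put $\varepsilon=h^{1/3}$. We construct an operator $A$ with $[A,M]=O(h^\infty)$ whose symbol equals the indicator of $D$ outside an $O(\varepsilon)$ collar of $\partial D$. We use the calculus $S_{1/3}$ (Zworski 2012). It suffices to treat one barrier at a time, with symbol $1$ on its inner side and $0$ on the other. The inner side is the union of the enclosed disks if $T$ is contractible, and the lower part of the cylinder otherwise.

Choose area coordinates $(\varphi,J)$ near $T$, with $J<0$ on the inner side, in which $\beta^r(\varphi,0)=(\varphi+\omega,0)$. Area preservation gives $J\circ\beta^r=J+O(J^2)$. Transport the coordinates to the other curves by $\beta$, and set $Y=J/\varepsilon$. Let $\chi$ be smooth, equal to $1$ for $Y\le-1$ and to $0$ for $Y\ge1$, and strictly decreasing in between. On each curve we seek the symbol in the form
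\[
\chi(Y)+\sum_{k\ge1}\varepsilon^kA_k(\varphi,Y),\qquad A_k=0\ \hbox{ for }|Y|\ge1 .
\]

In Egorov's expansion for $M^{-1}AM$, the term $h^k$ contains at most $2k$ derivatives of the symbol, so it is $O(\varepsilon^k)$. By Taylor expansion in $J$, the symbol of $Z=M^{-1}[A,M]$ therefore has an expansion $\sum_{k\ge1}\varepsilon^kZ_k(\varphi,Y)$, with $Z_k=0$ for $|Y|\ge1$. Adding $\varepsilon^kA_k$ leaves the lower orders unchanged. It adds $A_k\circ\beta_0-A_k$ to $Z_k$, where $\beta_0$ is the motion on the barrier at fixed $Y$. Since $\omega$ is Diophantine, we can cancel $Z_k$ provided that $\overline Z_k(Y)=0$, where $\overline Z_k$ is $\int Z_k\,d\varphi$ summed over the $r$ curves.

To verify this condition we claim that
\begin{equation}
\tr M^{-1}[A^l,M]=O(h^\infty),\qquad l=1,2,\dots \label{trace}
\end{equation}
For contractible $T$, the operator $A^l$ is compactly microlocalized in $\Gamma$, and (\ref{trace}) is cyclicity of the trace. Otherwise $A^l$ differs by such an operator from $\Pi=\chi(-2ih\partial_s)$, so we need only consider $\tr M^{-1}[\Pi,M]$. Deform the table to the disk by decreasing $\lambda$, rescaling to keep the perimeter fixed. Modulo $O(h^\infty)$ the derivative of this trace is $\tr[\Pi,\dot MM^{-1}]=0$. For the disk, $M$ commutes with $\Pi$ by rotation invariance. This proves (\ref{trace}).

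Now suppose $Z_1=\dots=Z_{k-1}=0$. Modulo $O(h^\infty)$ we have $M^{-1}[A^l,M]=(A+Z)^l-A^l$, whose trace is
\[
\frac{\varepsilon^{k+1}}{2\pi h}\Big(l\int_{-1}^1\chi(Y)^{l-1}\overline Z_k(Y)\,dY+O(\varepsilon)\Big).
\]
By (\ref{trace}) all these integrals vanish. Polynomials in $\chi$ are dense in $C[-1,1]$, so $\overline Z_k=0$. Induction and Borel summation give $A$.

{\em Step 2: the quasimode.} Modulo $O(h^\infty)$ in every Sobolev norm,
\[
{\cal S}Af=h\Lambda A(1-M)f=\Lambda A\Lambda^{-1}{\cal S}f=0 .
\]
So the single layer potential of $h^{-1}Af$ has boundary values $O(h^\infty)$. For outgoing solutions outside a convex obstacle, $\|\partial_nu\|\le C(\|\partial_su\|+h^{-1}\|u\|)$ in $L^2$ of the boundary (Morawetz and Ludwig 1968). Hence the exterior normal derivative is also $O(h^\infty)$.

Inside the table, subtract an $O(h^\infty)$ extension of the boundary values. By the jump relation, the resulting function $u_j$ has $h\partial_nu_j=Af+O(h^\infty)$. By (\ref{rellich}) it is bounded, so it is a quasimode. Its measure on $\Gamma$ agrees with that of $\Psi_j$ on $D$ and vanishes off $\overline D$. By (\ref{rellich}) the suspension of this measure accounts for all the mass, so there is no gliding part. For the complementary cell take $\Psi_j-u_j$, whose boundary function is $(1-A)f+O(h^\infty)$. $\Box$

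Lemmas 1 and 2 give the principle on which both theorems rest.

{\bf Proposition.} {\em Let $\lambda\notin\cN_0$, let $\mu$ be a quantum limit, and let $D$ be a cell with $\mu(D)>0$. Then $v(\mu)=v(\mu')$ for some invariant measure $\mu'$ carried by $\overline D$ with $\mu'(D)>0$.}

\section*{Velocities in a KAM annulus}

Let $F=\beta^r$ be a return map, and sum $a$ and $b$ over the $r$ bounces. In this section $\simeq$ refers to $F$. Fix $n\ge2$, let $N$ be large depending on $n$, and let $\gamma$ be small. We call an annulus {\em normal} if it has analytic coordinates $(\theta,I)$, with $I$ in a compact interval $\cI$, in which $F$ is exact symplectic and
\[
F=(\theta+\omega(I),I)+O(\gamma^N),\quad a\simeq a_0(I)+O(\gamma^N),\quad b\simeq b_0(I)+O(\gamma^N).
\]
These estimates are required on a complex neighbourhood of fixed size. There $\omega$, $a_0$, $b_0$ and $1/b_0$ are to be bounded, and $|\omega'|$ comparable to a number $\tau\in[\gamma,1]$, with constants independent of $\gamma$. Put $v_*=a_0/b_0$ and
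\[
\cI_\gamma=\{I\in\cI:\ |\omega(I)/2\pi-l/q|\ge\gamma^nq^{-3}\hbox{ for all }l/q\}.
\]
Summing the excluded intervals shows that $\cI\setminus\cI_\gamma$ has length $O(\gamma^{n-1})$.

We use the KAM theorem for maps (P\"oschel 1982, Shang 2000), whose smallness condition and estimates involve only fixed powers of the Diophantine constant and the twist. For $N$ large it gives, for each $I\in\cI_\gamma$, a smooth invariant curve
\[
T_I:\ \varphi\mapsto(\varphi,I)+O(\gamma^{n+2})
\]
on which $F$ is the rotation by $\omega(I)$. The error bound holds in $C^6$ with respect to $\varphi$ and in the Lipschitz norm with respect to $I$. Write $T_I$ as the graph of $\rho_I(\theta)$, and let $v_I$ be its velocity.

{\bf Lemma 3.} {\em (i) The function $v_I-v_*(I)$ on $\cI_\gamma$ is $O(\gamma^2)$ in the Lipschitz norm.

(ii) An invariant measure in the closed region between $T_I$ and $T_{I'}$ has $|v-v_I|\le C_0|I-I'|$.

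(iii) Suppose $v_*'\ge\gamma$. An invariant measure in the annulus lying on or above $T_I$ has $v\ge v_I$, and one lying on or below it has $v\le v_I$. Equality holds only for the measure of $T_I$.}

{\em Proof.} Clearly $v_I=v_*(I)+O(\gamma^{n+2})$. Replace $a$ and $b$ by their normal forms. On $T_I$ the function $a-v_Ib$ has mean zero and is $O(\gamma^{n+2})$ in $C^6$. By Fourier series it equals $W(\varphi+\omega)-W(\varphi)$ with $W'=O(\gamma^2)$. Regard $W$ as a function of $\theta$ on the whole annulus and subtract $W\circ F-W$. The result vanishes on $T_I$, and its derivative in the action is $a_0'-v_Ib_0'+O(\gamma^2)$. Integrating from $T_I$ to the point $(\theta,J)$ gives
\begin{equation}
a-v_Ib\simeq b_0(J)\big[v_*(J)-v_*(\rho_I(\theta))\big]+O\big(\gamma^2|J-\rho_I(\theta)|\big). \label{compare}
\end{equation}
Integrating (\ref{compare}) against an invariant measure gives (ii) and (iii). Integrating it over $T_{I'}$, and using the Lipschitz bound on $\rho_I-I$, gives (i). $\Box$

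\section*{The main island}

We prove parts (a) and (b) of Theorem 1.

{\em The orbit $O$ has the least velocity.} Let ${\bf U}_1=(xy^2,5y)$. Since $|w|\le5/4$,
\[
{\bf p}\cdot(\nabla{\bf U}_1){\bf p}=y^2p_x^2+2xyp_xp_y+5p_y^2\ge\tfrac12(y^2+p_y^2).
\]
On the boundary both $y$ and $n_y$ are $O(|\sin\arg z|)$. By (\ref{V}), the field $C(z^2-1)-{\bf U}_1$ therefore has nonnegative normal component for a large $C=C(\lambda)$. Reflections and gliding can only decrease its scalar product with ${\bf p}$. Time averaging shows that every invariant probability measure satisfies
\begin{equation}
2C\,v(\mu)\ge\int(y^2+p_y^2)\,d\mu. \label{min}
\end{equation}
The integrand vanishes only on $O$. This bound needs no information about the chaotic component.

{\em Twist.} On the boundary $w+\lambda=z(1+2\lambda\cos\arg z)$. The chord joining $\arg z=t_0$ to $\arg z=\pi+t_1$ thus has length $L$ given by
\[
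L^2=r_0^2+r_1^2+2r_0r_1\cos t,
\]
where $r_0=1+2\lambda\cos t_0$, $r_1=1-2\lambda\cos t_1$ and $t=t_0-t_1$. Put $c=1-4\lambda^2$ and $e=4\lambda/c$. Then $L=2+L_2+L_4+\dots$, with
\begin{align*}
L_2&=\lambda(t_1^2-t_0^2)-\frac c4t^2,\\
L_4&=\frac{\lambda}{12}(t_0^4-t_1^4)+\Big(\frac c{48}-\frac{c^2}{64}\Big)t^4
+\frac{\lambda(c-2)}8(t_1^2-t_0^2)t^2-\frac{\lambda^2}2(t_1^2+t_0^2)t^2 .
\end{align*}
The linearized reflection law says that the two neighbours of $t_0$ along an orbit add up to $2(1+e)t_0$, and those of $t_1$ to $2(1-e)t_1$. So $O$ is elliptic exactly when $e<1$, that is, when $\lambda<(\sqrt2-1)/2$. With $\sin\alpha=e$, the linear oscillation is a multiple of
\[
t_0=\sqrt{1-e}\,\cos\varphi,\qquad t_1=\sqrt{1+e}\,\cos(\varphi+\alpha),
\]
and $\beta^2$ advances $\varphi$ by $2\alpha$. We define $\cN$ as $\cN_0$ together with the countably many $\lambda$ for which $\alpha/\pi$ is rational.

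There is no cubic term. Hence the first Birkhoff coefficient is a nonzero multiple of the mean of $L_4$ over this oscillation; the two chords have the same mean. The polynomials $t_0^4-t_1^4$, $t^4$, $(t_1^2-t_0^2)t^2$ and $(t_1^2+t_0^2)t^2$ have means $-3e/2$, $3e^4/2$, $3e^3/2$ and $e^2+e^4/2$. Using $ce=4\lambda$ we get
\begin{equation}
\langle L_4\rangle=-\frac{\lambda e}{8}(1+\lambda e)(1+2e^2)\ne0. \label{twist}
\end{equation}

{\em The tori.} As $\alpha/\pi$ is irrational, $F=\beta^2$ has a Birkhoff normal form at $O$ to any finite order, with action $J$. To the same order, the angle dependent Taylor terms of $a$ and $b$ can be removed by coboundaries. By (\ref{V}), $a$ vanishes at $O$ and its quadratic part is nonnegative and nonzero. Also $b=4$ at $O$. So $v_*=c_1J+O(J^2)$ with $c_1>0$.

Put $J=dI$ with $I\in[\frac12,2]$, where $d=2^{-i}$ is small, and take $\gamma=d^2$. By (\ref{twist}) these overlapping annuli are normal, with uniform constants, $\tau=d$ and $dv_*/dI\ge\gamma$. Take all their curves $T_I$. Any two are disjoint or equal, since each is a minimal set. Together with $O$ they form a compact nested family, which omits a fraction $O(d^{2n-2})$ of each annulus. This gives (a).

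By Lemma 3 the velocity $v_T$ is continuous and strictly increasing outwards along the family, and it tends to $0$ at $O$. Each gap is thin enough for Lemma 3(iii) to apply from both of its edges. So the invariant measures in an open gap have velocities strictly between those of the edges. By (\ref{min}), the measures outside the last torus have velocity at least some $c'>0$. Keep only the tori up to one with $v_T<c'$, and let $\cK$ be their union with $O$.

By ergodic decomposition, for each torus $T$ of $\cK$, all invariant measures on its closed inner side have $v\le v_T$. All those on its closed outer side, anywhere in $\cX$, have $v\ge v_T$. Equality holds only for the measure of $T$. For a quantum limit $\mu$ the Proposition now gives
\begin{equation}
\mu(\hbox{inside }T)>0\ \Rightarrow\ v(\mu)<v_T,\qquad
\mu(\hbox{outside }T)>0\ \Rightarrow\ v(\mu)>v_T, \label{order}
\end{equation}
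where inside and outside are open sets.

Suppose $\mu(\cU)>0$, so that $v(\mu)$ is less than the velocity of the outermost torus. If $v(\mu)=0$, then $\mu$ is carried by $O$, by (\ref{min}). If $v(\mu)=v_T$ for a torus $T$, then $\mu$ is carried by $T$, by (\ref{order}). Otherwise $v(\mu)$ lies between the velocities of the edges of a gap, and (\ref{order}) confines $\mu$ to the closure of that gap. This proves (b).

\section*{Small deformations}

We construct $\cK_\lambda$ and prove the assertions of Theorem 2 about its measure and about supports. The velocities are no longer ordered. We show instead that the gaps and resonance layers occupy few of the velocities taken by the tori.

{\em Expansion.} Let $\psi$ be the angle of the normal. The support function about $w=0$ is $\max_t[\cos t+\lambda\cos(\psi+2t)]$, a power series in $\lambda e^{i\psi}$ and $\lambda e^{-i\psi}$. Its terms in $\eta=\lambda e^{i\psi}$ alone are given by the stationary value of $(\zeta+\zeta^{-1}+\eta\zeta^2)/2$ near $\zeta=1$. This value is $1+\eta/2-\eta^2/2+\eta^3-21\eta^4/8+\dots$ Removing the first harmonic by a translation, we obtain
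\[
\frac PR=1+\sum_{q\ge2}P_q\cos q\psi,\qquad P_q=c_q\lambda^q+O(\lambda^{q+2}),
\]
with $c_2=-1$, $c_3=2$ and $c_4=-21/4$.

Rescale the table by $1/R$. The bounce map on oriented lines has generating function $S=2(P/R)\sin\delta$, where $\psi-\delta$ and $\psi+\delta$ are the normal angles of the two lines (Bialy and Mironov 2017). For the disk the action is $I=\cos\delta$, and the map is $\psi\mapsto\psi+2\delta$. Since $V=\partial_\lambda P$ up to a translation, (\ref{ab}) becomes
\[
v-v_0=\int\partial_\lambda S\,d\nu\Big/\int S\,d\nu .
\]
The function $S$ has no term of order $\lambda$, and its term of order $\lambda^k$ has harmonics of degree at most $k$.

We call $\delta=\pi l/q$, in lowest terms, a {\em strong} resonance if $q=2,3$ or $4$. In the coordinates $(\psi,\delta)$ the map $\beta$ is analytic on the closed cylinder and is the identity on its boundary. So $(W\circ\beta-W)/\sin\delta$ is analytic whenever $W$ is. At $\lambda=0$ this operation multiplies the $k$th harmonic by $(e^{2ik\delta}-1)/\sin\delta$, which for $k\ne0$ does not vanish at $\delta=0,\pi$. Through order $\lambda^3$ the function $\partial_\lambda S$ produces only harmonics of degree at most $4$. Removing them order by order gives
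\begin{equation}
\partial_\lambda S\simeq2\sin\delta\,\big(\lambda^3\tan^2\delta+O(\lambda^4)\big),\qquad
S=2\sin\delta\,\big(1+O(\lambda^2)\big), \label{tan}
\end{equation}
uniformly on closed subintervals of $[0,\pi]$ that avoid the strong resonances.

To find the coefficient in (\ref{tan}), we average over the first order invariant curve. On it the line angles are $\varphi+B\sin2\varphi$, with $\varphi$ advancing by $2\delta$. The linearized reflection law reads $4P_2\sin^3\delta=2B\sin\delta\sin^22\delta$, so $B=P_2/(2\cos^2\delta)$. To leading order the mean of $\partial_\lambda S$ is $2\dot P_2B\sin^3\delta=2\lambda^3\sin\delta\tan^2\delta$, as stated.

{\em Primary annuli.} Take $n=2$ and $\gamma=\lambda^4$, and carry out perturbation theory to the fixed order $N_1=4N+10$. Fix a small $\kappa>0$. Remove the $\kappa$-neighbourhoods of all $\delta=\pi l/q$ with $q\le N_1$, including $0$ and $\pi$. On the remaining intervals no divisor vanishes, so the ordinary normal form makes them normal annuli with $\tau=1$. We call them primary. Their number is independent of $\kappa$ and $\lambda$. By (\ref{tan}) and analyticity in $\lambda$,
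\begin{equation}
v_*=v_0+\lambda^3\tan^2\delta+O(\lambda^4)\quad\hbox{in }C^1 . \label{vstar}
\end{equation}

{\em Strong resonances.} Work in a neighbourhood of a strong resonance, of size depending only on $N_1$. The resonant normal form represents $\beta$, up to $O(\lambda^{N_1})$, as the rotation by $2\pi l/q$ composed with the time one map $\Phi^1$ of a Hamiltonian of period $2\pi/q$ in $\theta$:
\[
H=H_0(I,\lambda)+\lambda^q\big(C_q\cos q\theta+O(\lambda)+O(I-I_*)\big).
\]
Here $I_*$ is a nondegenerate critical point of $H_0$. At each order, the harmonics $k$ not divisible by $q$ are removed using the divisor $e^{2ik\delta}-1$. The others are absorbed into $H$ using the divisor $(e^{ik\Omega}-1)/(ik\Omega)$, where $\Omega=2\delta-2\pi l/q$. Neither divisor vanishes in the neighbourhood.

The same two steps reduce the observables:
\[
\partial_\lambda S\simeq\int_0^1\bar a\circ\Phi^t\,dt+O(\lambda^{N_1}),\qquad
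S\simeq\int_0^1\bar b\circ\Phi^t\,dt+O(\lambda^{N_1}).
\]
The functions $\bar a=\lambda^{q-1}(\alpha_q(\theta,I)+O(\lambda))$ and $\bar b=2\sin\delta+O(\lambda^2)$ have period $2\pi/q$.

For $q=2,3$ the leading terms come directly from the $q$th harmonic of $S$, because products of perturbations begin at order $\lambda^4$. So $C_q$ is a nonzero multiple of $c_q$, and $\alpha_q=\pm2qc_q\sin\delta\cos q\theta$ at the resonance. The coefficient $C_4$ is a nonzero multiple of $c_4$ plus a universal multiple of $c_2^2$. It vanishes for an ellipse, which has a whole curve of period four orbits by Poncelet's theorem. The ellipse with support function $(1+2c_2\lambda^2\cos2\psi)^{1/2}$ has $c_4=-c_2^2/4$. Hence our $C_4$ is a nonzero multiple of $c_4+c_2^2/4=-5$.

Put $I-I_*=dY$ and consider $d^{-2}(H-H_0(I_*,\lambda))$. There are two ranges of $d$.

For $d=\lambda^{q/2}$ this Hamiltonian converges on bounded complex sets to the pendulum $\frac12H_0''Y^2+C_q\cos q\theta$. Remove the sets on which the pendulum energy is within $\kappa$ of one of its two critical values. Elsewhere the pendulum has analytic action-angle variables with nonzero twist, and these persist on any bounded range of $Y$.

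For $Y_0\lambda^{q/2}\le d\le d_0$, with $Y_0$ large and $d_0$ small and fixed, the Hamiltonian is uniformly close to $\frac12H_0''Y^2$ near $\frac12\le|Y|\le2$. It then has action-angle variables and twist with uniform bounds. We take dyadic values of $d$ in this range, and $\kappa$ much smaller than $d_0$.

All these annuli are normal for $F=\beta^q$, with $\tau=d\ge\lambda^2$. Indeed, $\bar a$ and $\bar b$ differ from their angle averages by derivatives along $\Phi^t$ of functions of size $O(1/d)$. These derivatives integrate to coboundaries of $\Phi^q$. Rescaling, and replacing $\Phi^q$ by $F$, cost at most a factor $\lambda^{-4}$ in the errors.

The curves $T_I$ of these annuli give barriers. A librational curve has $q$ disjoint images, one in each island. A rotational curve meets its image under $\beta$, by area preservation, and so equals it, by minimality.

{\em The remaining cells.} We now have $O(|\log\lambda|)$ overlapping normal annuli. Cover the points that are not strictly between the extreme curves of an annulus by cells bounded by nearby curves $T_I$. The number of these cells depends only on $N_1$, and they are of two kinds.

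The first kind are the strips of width $O(\kappa)$ about the resonances with $q\ge5$, and the region next to $\delta=0,\pi$, gliding orbits included. By (\ref{tan}), the velocities in each fill at most an interval of length $C\kappa\lambda^3+O(\lambda^4)$.

The second kind are the island centres and separatrix layers of the strong resonances. There, modulo rotation by $2\pi/q$, the map is the identity plus $d$ times the pendulum vector field plus $o(d)$. So as $\lambda\to0$, invariant probability measures accumulate only on invariant measures of the pendulum with energy within $O(\kappa)$ of a critical value. As $\kappa\to0$ these tend to the point mass at the equilibrium, which is the only invariant probability measure on the critical level.

Consequently $(v-v_0)/\lambda^{q-1}$ tends, uniformly over the measures in the closed cell, to the value of $\alpha_q/(2\sin\delta)$ at that equilibrium. For $q=4$ the velocities thus fill at most an interval of length $o(\lambda^3)$, in the limit $\lambda\to0$ followed by $\kappa\to0$. For $q=2,3$ the value is $\pm qc_q\ne0$, so that $|v-v_0|\ge\lambda^2$ when $\kappa$ and $\lambda$ are small.

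{\em Definition of $\cK_\lambda$.} Let $\cV$ be an open set of real numbers containing
\begin{itemize}
\item the velocities of all invariant measures in the closures of the remaining cells;
\item the velocities of the extreme curves of each normal annulus;
\item the intervals of radius $3C_0(I'-I)$ about $v_I$ and $v_{I'}$, for every gap $(I,I')$ of every set $\cI_\gamma$.
\end{itemize}
The last intervals have total length $O(\lambda^4|\log\lambda|)$. We can therefore choose $\cV$ so that
\begin{equation}
\lim_{\kappa\to0}\ \limsup_{\lambda\to0}\ \lambda^{-3}\,\big|\cV\cap\{|v-v_0|\le\lambda^2/2\}\big|=0. \label{bad}
\end{equation}
Let $\cK_\lambda$ be the union of all tori $T_I$ with $v_I\notin\cV$. It is compact.

Let $\mu$ be a quantum limit and take a point of its support. The Proposition applies to every cell containing this point. If the point lies in a remaining cell, then $v(\mu)\in\cV$. Otherwise it lies strictly between the extreme curves of a normal annulus.

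Suppose it lies in the closure of a gap there, and take the longer gap if it lies in two. It is then enclosed by two curves, one of them an edge of that gap, whose actions differ by at most twice the gap length. Lemma 3(ii) gives $v(\mu)\in\cV$ again. In the only other case the point lies on a curve $T_I$ accumulated by others from both sides, and Lemma 3(ii) gives $v(\mu)=v_I$.

Thus $v(\mu)\notin\cV$ implies that the support lies in $\cK_\lambda$. Conversely, suppose the support meets a torus $T_I$ of $\cK_\lambda$. By the choice of $\cV$, this curve is accumulated from both sides, so $v(\mu)=v_I\notin\cV$. This proves the assertion about supports.

Finally fix $\delta_0>0$, and consider the parts of the primary annuli at distance at least $\delta_0$ from $\delta=0,\pi/2,\pi$. By (\ref{vstar}) and Lemma 3(i), on each of them $v_I-v_0=O(\lambda^3)$ and
\[
|v_I-v_{I'}|\ge c\,\delta_0\lambda^3|I-I'|
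\]
for small $\lambda$, with $c>0$ independent of $\kappa$. By (\ref{bad}), the set of such $I$ with $v_I\in\cV$ has length tending to zero as $\lambda\to0$ and then $\kappa\to0$. The other omitted actions have length $O(\delta_0+\kappa)+O(\lambda^4)$. The Lipschitz bound on $\rho_I-I$ converts these lengths into areas. Since $\delta_0$ is arbitrary, letting $\kappa$ tend to zero slowly with $\lambda$ gives $\mu_L(\cK_\lambda)\to1$.

\section*{Counting the states}

{\bf Lemma 4.} {\em Let $\cK$ be compact and invariant, and let $\cK_0\subset\cK$ have Liouville measure zero. Let $\cM$ be a compact set of probability measures carried by $\cK$. Suppose that every quantum limit either belongs to $\cM$ or gives no mass to $\cK\setminus\cK_0$. Then $\cK$ separates the spectrum, with all limits along $\cR$ in $\cM$.}

{\em Proof.} The $\mu_j$ form a relatively compact set in the weak topology, for which we fix a metric. Let $\varpi$ be a limit point of the empirical distributions of $\mu_1,\dots,\mu_N$. It is carried by quantum limits, and its barycentre is $\mu_L$ by (\ref{weyl}). Hence
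\[
\mu_L(\cK)=\int\mu(\cK\setminus\cK_0)\,d\varpi(\mu)\le\varpi(\cM).
\]
So for each $\epsilon>0$, the indices with ${\rm dist}(\mu_j,\cM)<\epsilon$ have lower density at least $\mu_L(\cK)$. The same holds for $\cR=\{j:{\rm dist}(\mu_j,\cM)<\epsilon_j\}$ if $\epsilon_j$ decreases to zero slowly enough.

Any limit point of $N^{-1}\sum_{j\le N,\,j\in\cR}\mu_j$ is carried by $\cK$, is at most $\mu_L$, and has mass at least $\mu_L(\cK)$. It therefore equals $\mu_L|_\cK$. Together with (\ref{weyl}) this gives both limits in (\ref{sep}). $\Box$

For Theorem 2, take $\cK_0$ empty and let $\cM$ consist of all probability measures on $\cK_\lambda$.

For Theorem 1(c), let $\cK_0$ be the countable union of the edges of the gaps and the outermost torus. Let $\cM$ consist of the invariant probability measures of $O$ and of the single tori. It is compact by unique ergodicity, and part (b) is the hypothesis of Lemma 4. Every neighbourhood of $O$, and of almost every torus, meets $\cK$ in positive measure. It therefore receives mass from some quantum limit in $\cM$. Since the set of quantum limits is closed, the measures of $O$ and of these tori are quantum limits themselves.

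This completes both proofs. In each case the fraction of eigenstates that belong to the chosen tori converges exactly to their classical measure.

\section*{Acknowledgements}

Varying a parameter to control eigenfunctions is the idea of Hassell (2010). Its use in mixed systems, by comparing level velocities, is due to Gomes (2018, 2023) and Gomes and Hassell (2022). Lemma 2 is a variant of the quantum normal form near a torus (Colin de Verdi\`ere 1977, Popov 2000); for tori that divide phase space see also Shnirelman's addendum to Lazutkin (1993). Stable orbits of this billiard were studied by Hayli et al (1987), and the twist coefficient of a general period two orbit was computed by Kamphorst and Pinto-de-Carvalho (2005).

\section*{References}

Arnold V I 1972 {\em Funct. Anal. Appl.} {\bf 6} 94

Asch J and Knauf A 1999 {\em Commun. Math. Phys.} {\bf 205} 113

Bialy M and Mironov A E 2017 {\em Adv. Math.} {\bf 313} 102

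Burq N 1997 {\em Ast\'erisque} {\bf 245} 167

Colin de Verdi\`ere Y 1977 {\em Invent. Math.} {\bf 43} 15

Fan K 1949 {\em Proc. Natl. Acad. Sci. USA} {\bf 35} 652

G\'erard P and Leichtnam E 1993 {\em Duke Math. J.} {\bf 71} 559

Gomes S 2018 {\em Nonlinearity} {\bf 31} 4108

Gomes S 2023 {\em Anal. PDE} {\bf 16} 119

Gomes S and Hassell A 2022 {\em J. Eur. Math. Soc.} {\bf 24} 1769

Hassell A 2010 {\em Ann. Math.} {\bf 171} 605

Hassell A and Zelditch S 2004 {\em Commun. Math. Phys.} {\bf 248} 119

Hayli A, Dumont T, Moulin-Ollagnier J and Strelcyn J-M 1987 {\em J. Phys. A: Math. Gen.} {\bf 20} 3237

Kamphorst S O and Pinto-de-Carvalho S 2005 {\em Exp. Math.} {\bf 14} 299

Lazutkin V F 1993 {\em KAM Theory and Semiclassical Approximations to Eigenfunctions} (Berlin: Springer)

Li Baowen and Robnik M 1994 {\em Preprint CAMTP/94-11}

Li Zhenhao and Zworski M 2026 {\em Preprint} arXiv:2609.36501

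Morawetz C S and Ludwig D 1968 {\em Commun. Pure Appl. Math.} {\bf 21} 187

Percival I C 1973 {\em J. Phys. B: At. Mol. Phys.} {\bf 6} L229

Popov G 2000 {\em Ann. Henri Poincar\'e} {\bf 1} 249

P\"oschel J 1982 {\em Commun. Pure Appl. Math.} {\bf 35} 653

Robnik M 1983 {\em J. Phys. A: Math. Gen.} {\bf 16} 3971

Shang Z 2000 {\em J. Dyn. Differ. Equ.} {\bf 12} 357

Zworski M 2012 {\em Semiclassical Analysis} (Providence: American Mathematical Society)

\end{document}
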